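\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Sh}{\operatorname{Sh}}

\title{A short disproof of the weak Hedetniemi Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an explicit $4$-coloring of the product of a Borsuk graph and a shift graph, both finite and of arbitrarily large chromatic number.
\end{abstract}
\maketitle

\section{Introduction}

Two vertices $(x,a)$ and $(y,b)$ of the tensor product $G\times H$ are adjacent when $x\sim y$ in $G$ and $a\sim b$ in $H$. Poljak and R\"odl \cite{PR} introduced the function
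$$f(n)=\min\{\chi(G\times H):\chi(G)\ge n,\ \chi(H)\ge n\},$$
where $G$ and $H$ range over finite simple graphs. Hedetniemi's conjecture asserts that $f(n)=n$, and its weak form asserts only that $f(n)\to\infty$.

The equality $f(n)=n$ holds for $n\le4$ by a theorem of El-Zahar and Sauer \cite{ES}, and Shitov \cite{Shitov} found that it fails for large $n$. After improvements in \cite{TZ,HW,Zhu}, Tardif \cite{Tardif} obtained $f(n)\le\lceil n/2\rceil+3$ and $f(5)=4$. Raanes \cite{Raanes} then announced the uniform bound $f(n)\le4$. His argument uses Hom complexes, Dold's theorem, and an existence theorem for equivariant maps between representation spheres of $\mathbb{Z}_{2p}$. Zeiss \cite[Section 3.1]{Zeiss} reports a gap in that argument, together with an unpublished correction which keeps the strategy and yields $f(n)\le5$. We prove the bound as Raanes stated it, by a direct construction.

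\begin{thm}\label{intro}
The Poljak--R\"odl function satisfies $f(n)\le4$ for every $n\in\N$.
\end{thm}

Together with \cite{ES}, this gives $f(n)=\min\{n,4\}$.

From \cite{Raanes} we keep the idea of using a Borsuk graph as one factor and choosing its parameter last, by uniform continuity. Our other factor is a shift graph of Erd\H{o}s and Hajnal \cite{EH}. We view the points of the sphere as polynomials, as in the moment curve proof of Gale's lemma \cite{Mat}, and evaluate them at the entries of a vertex of the shift graph. Since a polynomial has few roots, this produces an independent set in the product which every forward walk soon enters. That set receives one color, and the remaining three colors record a smoothed version of the time needed to reach it.

Coloring by the time needed to reach an independent set is a familiar device for Borel graphs generated by a function; see \cite{KST}. Shift graphs also occur in counterexamples to definable versions of Hedetniemi's conjecture \cite{TV,He}. The smoothing is the expected stopping time from Lindenstrauss's topological Rokhlin lemma \cite{Lin}. We use no results from these papers. The proof of Theorem \ref{intro} needs only the Borsuk--Ulam theorem and Ramsey's theorem, and these serve only to show that the two factors have large chromatic number.

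\section{Preliminaries}

Write $[N]=\{1,\dots,N\}$, and let $S^n$ be the unit sphere of $\R^{n+1}$ with the Euclidean norm. We identify $x=(x_0,\dots,x_n)\in S^n$ with the polynomial
$$x(t)=x_0+x_1t+\dots+x_nt^n.$$
This polynomial is nonzero, so it has at most $n$ real roots. For fixed $t$, the value $x(t)$ is linear in $x$.

We use the Borsuk--Ulam theorem in its covering form.

\begin{thm}[Lyusternik--Shnirel'man; see {\cite[Theorem 2.1.1]{Mat}}]\label{LS}
If $n+1$ open sets cover $S^n$, then one of them contains a pair of antipodal points.
\end{thm}

\begin{thm}[Ramsey \cite{Ramsey}]\label{Ram}
For all positive integers $n$ and $s$ there is an $N$ such that, whenever the $s$-element subsets of $[N]$ are colored with $n$ colors, some $(s+1)$-element subset of $[N]$ has all of its $s$-element subsets of the same color.
\end{thm}

\section{Construction of Counterexamples}

We begin with the two factors. Their lower bounds are classical, and we include the proofs.

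\begin{defn}
For $0<\ep<1$, fix a finite set $V\subset S^n$ such that the open balls of radius $\ep/2$ centered at the points of $V$ cover $S^n$. The \emph{Borsuk graph} $B(n,\ep)$ has vertex set $V$, with $x\sim y$ if $\|x+y\|<\ep$.

For $k\ge1$, the \emph{shift graph} $\Sh(k,N)$ has as vertices the tuples $a=(a_0,\dots,a_k)$ of elements of $[N]$ with $a_0<\dots<a_k$. Write $a\to b$ if $b_i=a_{i+1}$ for $0\le i<k$. Two vertices $a,b$ are adjacent if $a\to b$ or $b\to a$.
\end{defn}

Both graphs are finite and have no loops.

\begin{lem}\label{lower}
Let $n,k\ge1$. Then $\chi(B(n,\ep))>n$ for every $0<\ep<1$, and $\chi(\Sh(k,N))>n$ for some $N$.
\end{lem}

\begin{proof}
Given any coloring of $V$ with $n$ colors, form for each color the union of the open balls of radius $\ep/2$ centered at vertices of that color. By Theorem \ref{LS}, one of these unions contains two points $z$ and $-z$. So there are vertices $x,y$ of the same color with $\|x-z\|<\ep/2$ and $\|y+z\|<\ep/2$, and they are adjacent.

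Take $N$ from Theorem \ref{Ram} with $s=k+1$. For any coloring of $\Sh(k,N)$ with $n$ colors, there are $a_0<\dots<a_{k+1}$ such that the adjacent vertices $(a_0,\dots,a_k)$ and $(a_1,\dots,a_{k+1})$ have the same color.
\end{proof}

The independent set will consist of the pairs $(x,a)$ for which $x(a_0)$ and $x(a_1)$ both exceed a small constant $\delta$. The next lemma gives a continuous height function which, outside this set, drops by exactly $1$ when $x$ is negated and $a$ is shifted.

\begin{lem}\label{height}
Let $H=\Sh(k,N)$, where $k=3n+2$ and $N>k$. There are a number $\delta>0$ and a function $h:S^n\times V(H)\to\R$, continuous in the first variable, such that
$$h(x,a)=1+h(-x,b)\qquad\text{whenever } a\to b \text{ and } \min\{x(a_0),x(a_1)\}\le\delta.$$
\end{lem}

\begin{proof}
For $0\le j<k$, put
$$w_j(x,a)=\min\{(-1)^jx(a_j),\ (-1)^jx(a_{j+1})\}.$$
For every $(x,a)$, one of these numbers is positive. Indeed, the $n+1$ intervals $[a_{3i},a_{3i+2}]$, $0\le i\le n$, are disjoint, so one of them contains no root of $x$. On that interval $x$ has constant sign, and hence $w_{3i}(x,a)>0$ or $w_{3i+1}(x,a)>0$. As $S^n$ is compact and $H$ is finite, there is a $\delta>0$ with $\max_jw_j(x,a)\ge2\delta$ for all $(x,a)$.

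Let $\rho:\R\to[0,1]$ be continuous, equal to $1$ on $(-\infty,\delta]$, and equal to $0$ on $[2\delta,\infty)$. Set $r_j=\rho\circ w_j$ and
$$h=r_0+r_0r_1+\dots+r_0r_1\cdots r_{k-1}.$$
Then $h$ is continuous in $x$. By the choice of $\delta$, the last term of this sum is identically zero.

Suppose $a\to b$. The definition of $w_j$ gives $r_{j+1}(x,a)=r_j(-x,b)$ for $0\le j\le k-2$. Therefore
$$h(x,a)=r_0(x,a)\Bigl(1+\sum_{j=0}^{k-2}\ \prod_{i=0}^{j}r_i(-x,b)\Bigr)=r_0(x,a)\bigl(1+h(-x,b)\bigr),$$
where the second equality holds because the last term of $h(-x,b)$ vanishes. Finally, if $\min\{x(a_0),x(a_1)\}\le\delta$, then $r_0(x,a)=1$.
\end{proof}

We can now color the product. The following statement contains Theorem \ref{intro}.

\begin{thm}
For every $n$ there are finite simple graphs $G$ and $H$ with $\chi(G)>n$, $\chi(H)>n$ and $\chi(G\times H)=4$.
\end{thm}

\begin{proof}
We may assume $n\ge3$. By Lemma \ref{lower}, choose $N$ so that $H=\Sh(3n+2,N)$ has $\chi(H)>n$. Take $\delta$ and $h$ from Lemma \ref{height}. By uniform continuity, there is an $\ep\in(0,1)$ such that all $x,y\in S^n$ with $\|x+y\|<\ep$ satisfy
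\begin{equation}\label{close}
|x(t)+y(t)|<\delta\ \text{ for all }t\in[N],\qquad |h(-x,b)-h(y,b)|<\tfrac13\ \text{ for all }b\in V(H).
\end{equation}
Let $G=B(n,\ep)$. Then $\chi(G)>n$ by Lemma \ref{lower}. Define $c:V(G\times H)\to\{0,1,2,3\}$ by
$$c(x,a)=\begin{cases}
3&\text{if }x(a_0)>\delta\text{ and }x(a_1)>\delta,\\[2pt]
\bigl\lfloor\tfrac32h(x,a)\bigr\rfloor\bmod 3&\text{otherwise.}
\end{cases}$$

Let $(x,a)$ and $(y,b)$ be adjacent. Then $\|x+y\|<\ep$, and by symmetry we may assume $a\to b$. If both vertices had color $3$, then, since $b_0=a_1$, we would have $x(a_1)+y(a_1)>2\delta$, contrary to \eqref{close}. If neither has color $3$, then $h(x,a)=1+h(-x,b)$ by Lemma \ref{height}, so \eqref{close} gives
$$1<\tfrac32h(x,a)-\tfrac32h(y,b)<2.$$
The integer parts of $\tfrac32h(x,a)$ and $\tfrac32h(y,b)$ thus differ by $1$ or $2$, and so are distinct modulo $3$. Hence $c$ is a proper coloring, and $\chi(G\times H)\le4$.

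For the reverse inequality, El-Zahar and Sauer \cite{ES} proved that a product of two graphs of chromatic number at least $4$ has chromatic number at least $4$.
\end{proof}

\begin{rem}
The function $h$ has a simple meaning. Starting from $(x,a)$, repeatedly negate the polynomial and shift the tuple, stopping after $j$ steps with probability $1-r_j(x,a)$ if we have not stopped earlier. Then $h(x,a)$ is the expected number of steps. The walk stops only at pairs satisfying the condition for color $3$, and it stops soon enough that $a$ contains every entry it inspects. Stopping at random makes $h$ continuous, which is what allows us to replace $-x$ by an arbitrary neighbor of $x$ in $G$.
\end{rem}

\end{document}
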